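\documentclass{lmcs}
\usepackage{hyperref}
\usepackage{amssymb,amsmath}

\newcommand{\var}{\mathit{var}}
\newcommand{\dom}{\mathit{dom}}
\newcommand{\env}{\mathit{env}}
\newcommand{\lit}{\mathit{lit}}
\newcommand{\Imp}{\mathit{Imp}}
\newcommand{\SEMBC}{\mathsf{SEM_{BC}}}
\newcommand{\SEM}{\mathsf{SEM}}
\newcommand{\HER}{\mathsf{HER}}
\newcommand{\AT}{\mathsf{AT}}
\newcommand{\RAT}{\mathsf{RAT}}
\newcommand{\SPR}{\mathsf{SPR}}
\newcommand{\PR}{\mathsf{PR}}
\newcommand{\SR}{\mathsf{SR}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title[The Limits of Local Redundancy in SAT]{The Limits of Local Redundancy in SAT:\texorpdfstring{\\}{} Larger Environments and Exponential Lower Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
SAT solvers and their proof formats rely on redundancy properties, which justify adding or removing a clause. Kiesl, Seidl, Tompits, and Biere proved that semantic blocking is the most general redundancy property that is local, i.e., determined by the clauses at resolution distance one. In this paper, we strengthen their theorem in two ways. We first determine the most general redundancy property for every distance $r$ and show that these properties form a strict hierarchy. We then bound what local redundancy can achieve in a whole refutation. There are unsatisfiable 3-CNF formulas with $n$ variables and $O(n)$ clauses for which refutations that introduce no variables and delete no input clauses need $2^{\Omega(n)}$ steps, even if they combine all local redundancy properties with substitution redundancy. The exponent is optimal up to a constant factor, and the bound fails for distance two. Finally, we conclude that the proof systems $\SPR^-$, $\PR^-$, and $\SR^-$, for which superpolynomial lower bounds were open, do not simulate Frege systems. This answers a question of Buss and Thapen.
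\end{abstract}

\maketitle

\section*{Introduction}

Much of the reasoning in a SAT solver preserves only the satisfiability of a formula and not its set of models. Such reasoning is justified by \emph{redundancy properties}, which describe when a clause may be added or removed~\cite{JHB12}. The classical example is Kullmann's notion of a blocked clause~\cite{Kul99}. It is \emph{local}, in the sense that it depends only on the clause and its resolution partners. Kiesl, Seidl, Tompits, and Biere~\cite{KSTB18} found out how far a single local step can go. They generalized blocked clauses to set-blocked and super-blocked clauses, showed that super-blocking coincides with a semantic notion of blocking, and proved that this notion contains every local redundancy property.

Later work went beyond locality. Resolution asymmetric tautologies ($\RAT$)~\cite{JHB12} and set-blocked clauses were generalized to set-propagation redundancy ($\SPR$) and propagation redundancy ($\PR$)~\cite{HKB20}, and then to substitution redundancy ($\SR$)~\cite{BT21}. If new variables are allowed, all these properties yield proof systems as strong as extended resolution. They are therefore compared by means of refutations without new variables, which are marked by a superscript minus.

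In the absence of clause deletion, exponential lower bounds for such refutations are known for blocked clauses~\cite{Kul99}, for $\RAT$~\cite{BT21}, and, by a result of Yolcu~\cite{Yol24}, for set-blocked clauses. All three bounds concern pigeonhole formulas, which are easy for $\SPR^-$. Superpolynomial lower bounds for $\SPR^-$ were left open~\cite{YH23,Yol24}, and we know of none for semantic blocking. Buss and Thapen~\cite{BT21} asked whether $\SPR^-$ might even simulate Frege systems, and they named 3-XOR formulas as a candidate counterexample. Chi~\cite{Chi26} recently showed that sparse XOR formulas are easy if deletion is allowed.

In this paper, we first extend the theorem of Kiesl et al.\ from the resolution partners of a clause to environments of any radius $r$. For each $r$, we identify the most general redundancy property determined by such an environment, and we show that it grows strictly with $r$. We then turn from single steps to refutations and prove our main result: random regular 3-XOR formulas of large constant degree need refutations of length $2^{\Omega(n)}$, even if every local redundancy property may be used together with $\SR$. In fact, we can weaken locality to the requirement that a clause be redundant with respect to all subformulas. With radius two, in contrast, every unsatisfiable formula has a refutation of linear length.

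The plan of the lower bound is that of Buss and Thapen~\cite{BT21} and Yolcu~\cite{Yol24}: satisfy the long clauses of a refutation by a partial assignment, and show that adding short clauses does not help. The second part is where our contribution lies. We show that a substitution that justifies a short clause must behave like the identity, and that a suitable subformula rules out every useful local step. Rigid formulas were used before against symmetry rules~\cite{Urq99,Sze05}. Here, a stronger form of rigidity is needed, because a substitution only has to map clauses to \emph{consequences} of the current formula, and only under an assumption. We credit the standard tools where we use them, and we close by comparing the resulting proof systems with stronger ones.

\section{Preliminaries}

A \emph{literal} is a variable $x$ or its negation $\neg x$. We write $\bar l$ for the complement of a literal $l$, and $\bar L=\{\bar l\mid l\in L\}$. A \emph{clause} is a finite set of literals, read as a disjunction, and a \emph{formula} is a finite set of clauses, read as a conjunction. Since tautologies are always redundant, we assume that no clause contains complementary literals. The empty clause is $\bot$, and $\var(E)$ is the set of variables in $E$. An \emph{assignment} $\tau$ maps a set $\dom(\tau)$ of variables to $\{0,1\}$. It \emph{satisfies} a clause if it makes one of its literals true, and it \emph{falsifies} the clause if it makes all of them false.

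\begin{defi}
A clause $C$ is \emph{redundant} with respect to $F$ if satisfiability of $F\setminus\{C\}$ implies satisfiability of $F\cup\{C\}$. A \emph{redundancy property} is a set of such pairs $(F,C)$. A property is \emph{more general} than the properties it contains.
\end{defi}

\noindent The following notions and the subsequent theorem are due to Kiesl et al.~\cite{KSTB18}.

\begin{defi}
The \emph{resolution environment} of $C$ in $F$ is $\env_F(C)=\{D\in F\mid D\cap\bar C\neq\emptyset\}$. A redundancy property is \emph{local} if membership of $(F,C)$ depends only on $C$ and $\env_F(C)$. The clause $C$ is \emph{semantically blocked} in $F$ if every assignment over $\var(\env_F(C)\cup\{C\})$ that satisfies $\env_F(C)$ can be changed on $\var(C)$ so that it satisfies $\env_F(C)\cup\{C\}$. The set of these pairs $(F,C)$ is $\SEMBC$.
\end{defi}

\begin{thm}\label{thm:kstb}
$\SEMBC$ is the most general local redundancy property.
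\end{thm}

\noindent We also need some non-local properties. \emph{Unit propagation} extends an assignment by repeatedly satisfying the last unassigned literal of a clause whose other literals are false. We write $F\vdash_1 C$ if unit propagation on $F$, started from the smallest assignment that falsifies $C$, falsifies a clause of $F$. The pairs with $F\setminus\{C\}\vdash_1 C$ form the property $\AT$ of \emph{asymmetric tautologies}, which covers resolution and weakening. Resolving the falsified clause with the propagating clauses in reverse order gives a well-known fact:

\begin{prop}\label{prop:rup}
If $F$ has at most $n$ variables and $F\vdash_1 C$, then a subclause of $C$ can be derived from $F$ in at most $n$ resolution steps.
\end{prop}

\noindent A \emph{substitution} $\sigma$ over a set $V$ of variables maps each $x\in V$ to $0$, to $1$, or to a literal over $V$. It acts on literals and clauses in the obvious way. A disjunction $C\lor\sigma(D)$ is \emph{trivial} if it contains $1$ or complementary literals. Otherwise we drop the constant $0$ and regard it as a clause.

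\begin{defi}
A clause $C$ is \emph{substitution redundant} with respect to $F$ if there is a substitution $\sigma$ over $\var(F\cup\{C\})$, called the \emph{witness}, such that for each $D\in F\cup\{C\}$, either $C\lor\sigma(D)$ is trivial or $F\setminus\{C\}\vdash_1 C\lor\sigma(D)$. The set of these pairs $(F,C)$ is $\SR$.
\end{defi}

\noindent This is the liberal version of $\SR$ used in proof checking~\cite{GN21,Chi26}. It contains the original version~\cite{BT21}, which requires $\sigma(C)$ to be trivial. Further variables in the values of $\sigma$ would add nothing, as they can be replaced by $0$. The property $\SR$ contains $\AT$, with the identity as witness. It also contains $\RAT$, $\SPR$, and $\PR$, whose witnesses are partial assignments~\cite{HKB20,BT21}.

\begin{defi}
Let $\cP$ be a redundancy property. A \emph{$\cP^-$ refutation} of $F$ of \emph{length} $s$ is a sequence of formulas $F=F_0,\dots,F_s$ with $\bot\in F_s$ in which each $F_{i+1}$ arises from $F_i$ by
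\begin{itemize}
\item adding a clause $C$ with $\var(C)\subseteq\var(F)$ and $(F_i,C)\in\cP\cup\AT$, or
\item deleting a clause that does not belong to $F$.
\end{itemize}
\end{defi}

\noindent The usual definition allows no deletion at all, so our lower bound applies to it as well. We do not require that membership in $\cP$ can be checked efficiently.

\section{Observations on Local Redundancy}

We begin with a clause whose redundancy cannot be seen from its resolution environment.

\begin{exa}\label{ex:chain}
For $r\geq1$, let $\Imp_r=\{(\neg x_0\lor x_1),\dots,(\neg x_{r-1}\lor x_r)\}$ and $C=(x_0)$. The resolution environment of $C$ is $\{(\neg x_0\lor x_1)\}$. If $x_0$ and $x_1$ are false, then changing $x_0$ falsifies this environment, so $C$ is not semantically blocked. However, making all variables true satisfies $\Imp_r\cup\{C\}$. Hence $C$ is redundant with respect to $\Imp_r$ and all its subsets.
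\end{exa}

\noindent The example suggests two ways of relaxing locality. One is to inspect a larger environment, which we do in the next section. The other is to ask only that redundancy survive the removal of clauses.

\begin{defi}
A clause $C$ is \emph{hereditarily redundant} with respect to $F$ if it is redundant with respect to every $G\subseteq F$. The set of these pairs $(F,C)$ is $\HER$.
\end{defi}

\noindent Set-blocked clauses are hereditarily redundant, because set-blocking passes to subformulas. Yolcu~\cite{Yol24} uses this fact in his lower bound. The same holds for the non-local globally blocked clauses~\cite{KHB19}. Moreover, we have:

\begin{prop}\label{prop:her}
$\HER$ is strictly more general than every local redundancy property.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:kstb} and Example~\ref{ex:chain}, it suffices to show $\SEMBC\subseteq\HER$. Let $C$ be semantically blocked in $F$, let $G\subseteq F$, and let $\tau$ be an assignment over $\var(F\cup\{C\})$ that satisfies $G\setminus\{C\}$ and falsifies $C$. Every clause of $\env_F(C)$ meets $\bar C$, so $\tau$ satisfies $\env_F(C)$. We can thus change $\tau$ on $\var(C)$ so that it satisfies $\env_F(C)\cup\{C\}$. Only literals of $\bar C$ become false, so the clauses of $G$ outside $\env_F(C)$ remain satisfied.
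\end{proof}

\section{Semantic Blocking of Arbitrary Radius}

We enlarge the resolution environment by repeatedly adding resolution partners.

\begin{defi}
Let $\lit^0_F(C)=C$ and, for $r\geq1$,
\[
\env^r_F(C)=\bigl\{D\in F\setminus\{C\}\bigm| D\cap\overline{\lit^{r-1}_F(C)}\neq\emptyset\bigr\},\qquad
\lit^r_F(C)=C\cup\bigcup\env^r_F(C).
\]
A redundancy property is \emph{$r$-local} if membership of $(F,C)$ depends only on $C$ and $\env^r_F(C)$.
\end{defi}

\noindent Both sequences increase with $r$, and $1$-local means local. The corresponding notion of blocking restricts the \emph{direction} in which each variable may be changed.

\begin{defi}
Let $E=\env^r_F(C)$ and let $\tau$ be an assignment over $\var(E\cup\{C\})$. A \emph{repair} of $\tau$ is an assignment $\tau'$ over the same variables that satisfies $E\cup\{C\}$, such that every literal that is false under $\tau$ and true under $\tau'$ lies in $\lit^{r-1}_F(C)$. The clause $C$ is \emph{$r$-blocked} in $F$ if every such $\tau$ that satisfies $E$ has a repair. The set of these pairs $(F,C)$ is $\SEM_r$.
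\end{defi}

\noindent An assignment that satisfies $E\cup\{C\}$ is its own repair. For an assignment that falsifies $C$, changing variables of $C$ is the same as making literals of $C$ true. Hence $\SEM_1=\SEMBC$. Before we show that $\SEM_r$ is maximal, we note which changes of a formula are invisible within radius $r$.

\begin{lem}\label{lem:env}
Let $T$ be a formula none of whose clauses meets $\overline{\lit^{r-1}_F(C)}$, and let $F'=\env^r_F(C)\cup T$. Then $\env^i_{F'}(C)=\env^i_F(C)$ and $\lit^i_{F'}(C)=\lit^i_F(C)$ for $1\leq i\leq r$.
\end{lem}

\begin{proof}
By induction on $i$, we may assume that $\lit^{i-1}_{F'}(C)$ equals $L=\lit^{i-1}_F(C)$. No clause of $T$ meets $\bar L$, so $\env^i_{F'}(C)$ consists of the clauses of $\env^r_F(C)$ that meet $\bar L$. These are exactly the clauses of $\env^i_F(C)$, and both equalities follow.
\end{proof}

\noindent The case $r=1$ of the next theorem is Theorem~\ref{thm:kstb}. As in the proof by Kiesl et al., we freeze an assignment with unit clauses.

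\begin{thm}\label{thm:radius}
For every $r\geq1$, $\SEM_r$ is the most general $r$-local redundancy property. Moreover, $\SEM_r\subsetneq\SEM_{r+1}$.
\end{thm}

\begin{proof}
For a pair $(F,C)$, write $E=\env^r_F(C)$ and $L=\lit^{r-1}_F(C)$.

Let $C$ be $r$-blocked in $F$ and take an assignment over $\var(F\cup\{C\})$ that satisfies $F\setminus\{C\}$. Replace its restriction to $\var(E\cup\{C\})$ by a repair. The result satisfies $E\cup\{C\}$. Only literals of $\bar L$ have become false, and the other clauses of $F$ contain none of them. So $C$ is redundant. By Lemma~\ref{lem:env} with $T=\emptyset$, the set $L$ is determined by $C$ and $E$. Hence $\SEM_r$ is an $r$-local redundancy property.

Now let $\cP$ be $r$-local and suppose that $(F,C)\in\cP\setminus\SEM_r$. Take an assignment $\tau$ that satisfies $E$ and has no repair, and let
\[
F'=E\cup\{(l)\mid\tau(l)=1\text{ and }\bar l\notin L\}.
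\]
By Lemma~\ref{lem:env}, $\env^r_{F'}(C)=E$, so $(F',C)\in\cP$. But $\tau$ satisfies $F'$, whereas a satisfying assignment of $F'\cup\{C\}$ would be a repair of $\tau$. Thus $C$ is not redundant with respect to $F'$, a contradiction.

By Lemma~\ref{lem:env}, every $r$-local property is $(r+1)$-local, so $\SEM_r\subseteq\SEM_{r+1}$. For strictness, let $F=\Imp_r$ and $C=(x_0)$. Then $\env^r_F(C)=F$ and $x_r\notin\lit^{r-1}_F(C)$, so the all-false assignment has no repair at radius $r$. At radius $r+1$, the all-true assignment is a repair of every assignment, since $x_0,\dots,x_r\in\lit^r_F(C)$.
\end{proof}

\noindent By its definition, $\SEM_r$ is in $\Pi^P_2$, and already $\SEM_1$ is $\Pi^P_2$-complete~\cite{KSTB18}. From radius two on, a refutation can exploit this computational power in full.

\begin{prop}\label{prop:two}
Every unsatisfiable formula $F$ has a $\SEM_2^-$ refutation of length at most $2|F|+3$.
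\end{prop}

\begin{proof}
Assume $\bot\notin F$ and pick $x\in\var(F)$. For each $D\in F$ with $x\notin\var(D)$, add the weakenings $D\lor x$ and $D\lor\neg x$. The clauses that mention $x$ now form an unsatisfiable set $E$. For $l=x$ and then for $l=\neg x$, add the clause $(l)$ unless it is present. If no clause contains $\bar l$, then $(l)$ has empty environments and is $2$-blocked. Otherwise its environment of radius two contains $E$, so it is vacuously $2$-blocked. Finally, add $\bot$.
\end{proof}

\noindent In the next two sections, we show that radius one is exponentially weaker, even with the help of $\SR$.

\section{Hard Formulas from Parity Constraints}

Fix a set $V$ of $n$ variables, where $n$ is divisible by $3$. A \emph{form} is a polynomial of degree at most one over $\mathbb F_2$ in these variables. For a form $g$, $\var(g)$ is the set of variables with coefficient $1$. We identify $\neg x$ with $x+1$, so that assignments and substitutions act on forms.

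An \emph{equation} is a form $x+y+z+b$ with three distinct variables and a \emph{constant term} $b$. It is \emph{satisfied} if its value is $0$. A \emph{system} $\cQ$ is an indexed family of equations, and $F(\cQ)$ is the formula that contains, for each equation, the four clauses that exclude its violating assignments.

\begin{exa}
The equation $x+y+z$ contributes the clauses $(\neg x\lor y\lor z)$, $(x\lor\neg y\lor z)$, $(x\lor y\lor\neg z)$, and $(\neg x\lor\neg y\lor\neg z)$.
\end{exa}

\noindent For $I\subseteq\cQ$, let $\Sigma I$ be the sum of the equations in $I$, and let $\partial I$ be the set of variables that occur in exactly one of them. Then $\partial I\subseteq\var(\Sigma I)$, and counting occurrences gives
\begin{equation}\label{eq:boundary}
|\partial I|\geq2|\var(I)|-3|I|.
\end{equation}
We fix three constants, without trying to optimize them. Let $\gamma=2^{-50}$, and choose first an integer $d\geq32$ and then a real $\varepsilon>0$ such that
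\begin{equation}\label{eq:constants}
d\cdot\frac{\gamma}{48}\cdot\frac{(\gamma/8)^3}{2}\geq24,\qquad
e^{1-d/8}(2d+1)^2\leq1,\qquad
8e^4d\,(3\varepsilon)^{1/8}\leq\frac12.
\end{equation}
From now on, $n$ is sufficiently large in terms of these constants.

\begin{defi}
A system $\cQ$ in which every variable of $V$ occurs in exactly $d$ equations is \emph{good} if the following hold:
\begin{itemize}
\item[(G1)] Every $I\subseteq\cQ$ with $|I|\leq\varepsilon n$ has $|\partial I|\geq\frac34|I|$.
\item[(G2)] At most $\sqrt n$ sets $I\subseteq\cQ$ with $1\leq|I|\leq5$ have $|\var(I)|\leq2|I|$.
\item[(G3)] Every non-empty $S\subseteq V$ with $|S|\leq\gamma n$ contains a variable $x$ such that at least $3d/4$ equations $q$ have $\var(q)\cap S=\{x\}$.
\item[(G4)] For every $U\subseteq V$ with $|U|\geq\gamma n/4$ and every $b\in\{0,1\}$, at least $12n$ equations have all their variables in $U$ and constant term $b$.
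\item[(G5)] Let $M\subseteq V$ and let $f\colon M\to V$ be a map without fixed points that takes each value at most $\sqrt n$ times. Then fewer than $12n$ equations $q$ satisfy both $\var(q)\subseteq M$ and $f(\var(q))=\var(q')$ for some $q'\in\cQ$.
\end{itemize}
\end{defi}

\noindent Conditions (G1) and (G3) are expansion properties familiar from resolution lower bounds~\cite{BW01} and expander codes~\cite{SS96}. Condition (G5) is a variant, for maps that need not be injective, of the robust asymmetry of random hypergraphs studied by O'Donnell et al.~\cite{OWWZ14}.

A good system is unsatisfiable. Indeed, every assignment over $V$ has a constant value $a$ on some set of at least $n/2$ variables. By (G4), this set contains an equation with constant term $a+1$, whose value is $3a+a+1=1$.

To obtain good systems, we use Gallager's random construction~\cite{Gal62}. In each of $d$ independent \emph{rounds}, we write the variables into $n$ \emph{positions} in a uniformly random order and cut this sequence into $n/3$ consecutive triples. Each triple becomes an equation with an independent, uniformly random constant term.

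\begin{thm}\label{thm:good}
The random system is good with probability $1-o(1)$.
\end{thm}

\begin{proof}
For $t\leq n$, we have $n(n-1)\cdots(n-t+1)\geq(n!)^{t/n}\geq(n/e)^t$. Consider an event that depends on the entries in $t$ fixed positions, taken from any rounds. By the inequality, its probability is at most $e^t$ times its probability in the \emph{independent model}, where these entries are independent and uniform. The same comparison holds with the roles of variables and positions exchanged.

\medskip\noindent{\sc Conditions (G1) and (G2):}
Fix a set $I$ of $s\leq\varepsilon n$ equations and reveal its $3s$ entries in turn. Call an entry a \emph{repeat} if it equals an earlier one, so that there are $3s-|\var(I)|$ repeats. In the independent model, each entry is a repeat with conditional probability at most $3s/n$. The expected number of sets of size $s$ with at least $u$ repeats is therefore at most
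\[
\binom{dn/3}{s}e^{3s}\,2^{3s}\Bigl(\frac{3s}{n}\Bigr)^{u}\leq(8e^4d)^s\Bigl(\frac{3s}{n}\Bigr)^{u-s}.
\]
For $u=9s/8$, this is at most $2^{-s}$ by~\eqref{eq:constants}, and it tends to $0$ for each fixed $s$. So the sum over $1\leq s\leq\varepsilon n$ is $o(1)$. With probability $1-o(1)$, all these sets thus have $|\var(I)|\geq15s/8$, and~\eqref{eq:boundary} gives (G1). For $u=s\leq5$, the expectation is $O(1)$, and Markov's inequality gives (G2).

\medskip\noindent{\sc Condition (G3):}
Fix a set $S$ of $s\leq\gamma n$ variables and reveal their $ds$ positions in turn. Now call a position a repeat if it belongs to the same equation as an earlier one. In the independent model, this again has conditional probability at most $3s/n$. Since $2e(3\gamma)^{1/16}\leq1$ and $d\geq32$, the expected number of sets of size $s$ with at least $ds/8$ repeats is at most
\[
\binom ns(2e)^{ds}\Bigl(\frac{3s}n\Bigr)^{ds/8}\leq\Bigl(\frac{en}s\Bigr)^s\Bigl(\frac{3s}n\Bigr)^{2s}=\Bigl(\frac{9es}n\Bigr)^s.
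\]
As before, the sum over $1\leq s\leq\gamma n$ is $o(1)$. If there are fewer than $ds/8$ repeats, then fewer than $ds/4$ of the positions share their equation with another one. Averaging over $S$ gives (G3).

\medskip\noindent{\sc Condition (G4):}
Fix $U$ and $b$, and reveal the first $\lfloor\gamma n/24\rfloor$ equations of each round. Before each entry is revealed, at least $\gamma n/8$ variables of $U$ are unused in its round. Each of these equations thus lies within $U$ and has constant term $b$ with conditional probability at least $(\gamma/8)^3/2$. By~\eqref{eq:constants}, the number of such equations dominates a binomial variable with mean at least $24n$. By the Chernoff bound, it is below $12n$ with probability at most $e^{-3n}$. There are at most $2^{n+1}$ choices of $U$ and $b$.

\medskip\noindent{\sc Condition (G5):}
Suppose that $f$ violates (G5), and choose a target $q'$ for each of $12n$ equations $q$. For a uniformly random subset $R\subseteq\cQ$, each of them satisfies ``$q\in R$, and $q'=q$ or $q'\notin R$'' with probability at least $1/4$. Hence there is a set $P$ of exactly $3n$ of them such that $q'=q$ or $q'\notin P$ for all $q\in P$. As $f$ has no fixed point, the entries $x_1,x_2,x_3\in M$ of each $q\in P$ satisfy one of the following:
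\begin{itemize}
\item $f(x_1)\in\{x_2,x_3\}$, or
\item $f(x_1)$, $f(x_2)$, and $f(x_3)$ are entries of a single equation outside $P$.
\end{itemize}
Now fix $f$ and the index set $P$. In the independent model, condition on all entries outside $P$. The events just described are then independent for the different $q\in P$, and each has probability at most
\[
\frac2n+\frac{dn}3\Bigl(\frac{3\sqrt n}{n}\Bigr)^3\leq\frac{10d}{\sqrt n}.
\]
There are at most $(n+1)^n$ partial maps $f$ and at most $2^{dn/3}$ sets $P$. So (G5) fails with probability at most
\[
(n+1)^n\,2^{dn/3}\,e^{dn}\Bigl(\frac{10d}{\sqrt n}\Bigr)^{3n}=2^{O(n)}n^{-n/2}=o(1).\qedhere
\]
\end{proof}

\section{An Exponential Lower Bound}

Throughout this section, $\cQ$ is a good system and $F=F(\cQ)$. We set
\[
W=\frac{\varepsilon n}4,\qquad K=13(2d+1)^5,\qquad w=\frac{\varepsilon n}{16K}.
\]
Since $2Kw=W/2$, we have
\begin{equation}\label{eq:room}
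K(2w+\sqrt n)+\sqrt n\leq W.
\end{equation}
Although $F$ has no models, it has partial assignments that can play their role. The following construction is that of Grigoriev~\cite{Gri01} and Schoenebeck~\cite{Sch08}, viewed as a family of assignments in the sense of Atserias and Dalmau~\cite{AD08}.

\begin{defi}
For $U\subseteq V$ with $|U|\leq W$, let
\[
\Lambda(U)=\{\Sigma I\mid I\subseteq\cQ,\ |I|\leq\varepsilon n/2,\ \var(\Sigma I)\subseteq U\}.
\]
An assignment with such a domain $U$ is \emph{consistent} if it gives the value $0$ to all forms in $\Lambda(U)$. It is \emph{small} if it is consistent and $|U|\leq2w$. A small assignment $\beta$ \emph{forces} a form $g$ if every consistent extension of $\beta$ whose domain contains $\var(g)$ gives $g$ the value $0$.
\end{defi}

\noindent Restrictions of consistent assignments are consistent. The empty assignment is consistent, because $\Lambda(\emptyset)=\{0\}$ by (G1). A consistent assignment satisfies every equation of $\cQ$ within its domain. It therefore falsifies no clause of $F$, and every small assignment forces every equation of $\cQ$.

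\begin{lem}\label{lem:extend}
Let $\beta$ be consistent with domain $B$, and let $B\subseteq U\subseteq V$ with $|U|\leq W$. Then $\beta$ has a consistent extension with domain $U$. If a form $g$ over $U$ vanishes under all these extensions, then $\var(g+h)\subseteq B$ for some $h\in\Lambda(U)$.
\end{lem}

\begin{proof}
Let $\Sigma I$ and $\Sigma I'$ be in $\Lambda(U)$, with $|I|,|I'|\leq\varepsilon n/2$. Their sum is $\Sigma I''$ for the symmetric difference $I''$ of $I$ and $I'$. We have $|I''|\leq\varepsilon n$ and $\partial I''\subseteq U$, so (G1) gives $|I''|\leq4W/3\leq\varepsilon n/2$. Hence $\Lambda(U)$ is a vector space.

Let $A$ be the span of the forms $x+\beta(x)$ with $x\in B$. The consistent extensions of $\beta$ to $U$ are the common zeros of the space $\Lambda(U)+A$. If $1=h+a$ with $h\in\Lambda(U)$ and $a\in A$, then $h\in\Lambda(B)$ and $\beta(h)=1$, which contradicts consistency. So this space does not contain $1$. By linear algebra, it has a common zero, and it contains every form over $U$ that vanishes on all its common zeros.
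\end{proof}

\noindent Whenever we extend an assignment below, the size of the new domain is at most the left-hand side of~\eqref{eq:room}, so Lemma~\ref{lem:extend} applies. A first consequence is the \emph{sum rule}: if a small assignment $\beta$ forces several forms that together have at most six variables, then it forces their sum $g$. To see this, restrict a given consistent extension to $\dom(\beta)\cup\var(g)$ and then extend it to the remaining variables of the summands.

The next lemma isolates the equations that are strongly affected by a small assignment. It is a standard closure argument in the style of Alekhnovich and Razborov~\cite{AR01}.

\begin{lem}\label{lem:closure}
For every $B\subseteq V$ with $|B|\leq2w$, there is a set $J\subseteq\cQ$ such that $B'=B\cup\var(J)$ has at most $13|B|$ elements, and $|\partial I\setminus B'|>|I|/2$ for every non-empty $I\subseteq\cQ\setminus J$ with $|I|\leq\varepsilon n/2$.
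\end{lem}

\begin{proof}
Let $J$ be a largest set with $|J|\leq\varepsilon n$ and $|\partial J\setminus B|\leq|J|/2$; the empty set qualifies. By (G1), $\frac34|J|-|B|\leq\frac12|J|$. Thus $|J|\leq4|B|\leq\varepsilon n/2$ and $|B'|\leq13|B|$. For $I$ as in the statement,
\[
\partial(I\cup J)\setminus B\subseteq(\partial J\setminus B)\cup(\partial I\setminus B').
\]
So if $|\partial I\setminus B'|\leq|I|/2$, then $I\cup J$ contradicts the choice of $J$.
\end{proof}

\noindent Away from a small set of variables, the only short forced forms are those that come from single equations:

\begin{lem}\label{lem:forced}
For every small assignment $\beta$ with domain $B$, there is a set $X$ with $B\subseteq X\subseteq V$ and $|X|\leq K(|B|+\sqrt n)$ that has the following property. If $\beta$ forces a form $g$ with $1\leq|\var(g)|\leq3$ and $\var(g)\cap X=\emptyset$, then $\var(g)=\var(q)$ for some $q\in\cQ$.
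\end{lem}

\begin{proof}
Take $J$ and $B'$ from Lemma~\ref{lem:closure}. Let $Z$ be the set of variables that occur in the exceptional sets of (G2), so $|Z|\leq10\sqrt n$. Call two variables \emph{adjacent} if they occur in a common equation. Each variable is adjacent to at most $2d$ others. Hence the set $X$ of variables at distance at most $5$ from $B'\cup Z$ obeys the size bound.

Let $g$ be as in the statement. By Lemma~\ref{lem:extend}, $\var(g+\Sigma I_0)\subseteq B$ for some $I_0$ with $|I_0|\leq\varepsilon n/2$. For $I=I_0\setminus J$, we get $\var(g+\Sigma I)\subseteq B'$. Thus every variable of $g$ occurs in $I$, and $\partial I\setminus B'\subseteq\var(g)$. Lemma~\ref{lem:closure} now gives $|I|/2<3$, i.e., $|I|\leq5$.

Split $I$ into connected components, where two equations are linked if they share a variable. Let $I'$ be a component that contains a variable $x$ of $g$. All variables of $I'$ are within distance $5$ of $x$. Since $x\notin X$, none of them lies in $B'\cup Z$. It follows that $\partial I'\subseteq\partial I\setminus B'\subseteq\var(g)$ and that $|\var(I')|\geq2|I'|+1$. By~\eqref{eq:boundary}, $|I'|+2\leq|\partial I'|\leq3$. So $I'$ consists of a single equation $q$, and $\var(q)=\var(g)$.
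\end{proof}

\noindent We come to the two central lemmas. The first one deals with substitution redundancy. It says that a substitution that appears to preserve the equations also appears to be the identity.

\begin{lem}\label{lem:rigid}
Let $\beta$ be a small assignment and $\sigma$ a substitution over $V$. If $\beta$ forces $\sigma(q)$ for every $q\in\cQ$, then $\beta$ forces $\sigma(x)+x$ for every $x\in V$.
\end{lem}

\begin{proof}
We first show that $\sigma$ moves fewer than $\gamma n$ variables. Take $X$ from Lemma~\ref{lem:forced}. Let $H$ be the set of variables $y$ such that $\sigma(x)\in\{y,\neg y\}$ for more than $\sqrt n$ variables $x$. Then $|H|\leq\sqrt n$, so by~\eqref{eq:room}, $\beta$ has a consistent extension $\beta^*$ with domain $X\cup H$. Every $x$ with $\sigma(x)\neq x$ belongs to one of the four sets
\begin{align*}
U_a&=\{x\mid\var(\sigma(x))\subseteq X\cup H\text{ and }\beta^*(\sigma(x))=a\}\qquad(a=0,1),\\
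N&=\{x\mid\sigma(x)=\neg x\},\\
M&=\{x\mid\sigma(x)\text{ is a literal whose variable is not in }X\cup H\cup\{x\}\}.
\end{align*}
Here $U_a$ includes the variables with $\sigma(x)=a$. Suppose that one of these sets has at least $\gamma n/4$ elements.

\medskip\noindent{\sc Case 1:} $|U_a|\geq\gamma n/4$.
By (G4), some equation $q$ within $U_a$ has constant term $a+1$. Then $\beta^*(\sigma(q))=1$, although $\beta$ forces $\sigma(q)$.

\medskip\noindent{\sc Case 2:} $|N|\geq\gamma n/4$.
By (G4), some equation $q$ lies within $N$, and so $\sigma(q)=q+1$. A consistent extension of $\beta$ to the variables of $q$ gives this form the value $1$, although $\beta$ forces it.

\medskip\noindent{\sc Case 3:} $|M|\geq\gamma n/4$.
For $x\in M$, let $f(x)$ be the variable of $\sigma(x)$. The map $f$ has no fixed point. As it avoids $H$, it takes each value at most $\sqrt n$ times. By (G4), at least $12n$ equations $q$ lie within $M$. For each of them, the forced form $\sigma(q)$ has one or three variables, none of which is in $X$. By Lemma~\ref{lem:forced}, it has the same three variables as some $q'\in\cQ$. Hence $f(\var(q))=\var(q')$, contradicting (G5).

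\medskip\noindent
So $\sigma$ moves fewer than $\gamma n$ variables. Let $S$ be the set of all $x$ such that $\beta$ does not force $\sigma(x)+x$. All variables of $S$ are moved, so $|S|<\gamma n$. If $S$ is not empty, then (G3) yields an equation $q=x+y+z+b$ with $x\in S$ and $y,z\notin S$. We have
\[
\sigma(x)+x=\sigma(q)+q+(\sigma(y)+y)+(\sigma(z)+z).
\]
The four summands are forced and together have at most six variables. By the sum rule, $\sigma(x)+x$ is forced, contradicting $x\in S$. Hence $S$ is empty.
\end{proof}

\noindent The second lemma deals with hereditary redundancy. We use the Lov\'asz local lemma~\cite{AS}: if each of finitely many events has probability at most $p$ and is mutually independent of all but at most $k$ of the others, and if $ep(k+1)\leq1$, then with positive probability none of them occurs.

\begin{lem}\label{lem:pin}
For every small assignment $\beta$, there is a formula $G\subseteq F$ that has exactly one satisfying assignment over $V$, and this assignment extends $\beta$.
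\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:closure} to $\dom(\beta)$ and extend $\beta$ consistently to $B'$. This satisfies all equations of $J$. Complete the result to an assignment $\tau$ over $V$ by independent, uniformly random values. For $x\in V$, let $A_x$ be the event that $\tau$ satisfies at most $d/4$ of the $d$ equations that contain $x$.

Consider those of the $d$ equations that are not in $J$. By Lemma~\ref{lem:closure}, every non-empty sum of them has a variable outside $B'$. Their values under $\tau$ are therefore independent uniform bits. The remaining ones are always satisfied, so Hoeffding's inequality gives $\Pr[A_x]\leq e^{-d/8}$. The event $A_x$ depends only on the values of $x$ and the variables adjacent to it. It is thus mutually independent of all $A_y$ with $y$ at distance more than $2$ from $x$. At most $(2d+1)^2$ variables, including $x$, are within distance $2$ of $x$. By~\eqref{eq:constants} and the local lemma, we can fix $\tau$ so that no $A_x$ occurs.

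Let $\cQ'$ consist of the equations satisfied by $\tau$, and let $G=F(\cQ')$. Suppose that another assignment over $V$ satisfies $G$, and let $S\neq\emptyset$ be the set of variables on which it differs from $\tau$. Then every equation of $\cQ'$ has an even number of variables in $S$.

\medskip\noindent{\sc Case 1:} $|S|\leq\gamma n$.
Take $x\in S$ from (G3). Of the $d$ equations that contain $x$, at least $3d/4$ have exactly one variable in $S$, and more than $d/4$ belong to $\cQ'$. Some equation has both properties, a contradiction.

\medskip\noindent{\sc Case 2:} $|S|>\gamma n$.
Then $\tau$ has a constant value $a$ on some $U\subseteq S$ with $|U|\geq\gamma n/2$. By (G4), some equation within $U$ has constant term $a$. It belongs to $\cQ'$ and has three variables in $S$, a contradiction.
\end{proof}

\noindent We are now ready to prove the main result.

\begin{thm}\label{thm:main}
There is a constant $c>0$ such that, for every sufficiently large $n$ divisible by $3$ and every good system $\cQ$ over $n$ variables, every $(\HER\cup\SR)^-$ refutation of $F(\cQ)$ has length at least $2^{cn}$.
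\end{thm}

\begin{proof}
Let $F_0,\dots,F_s$ be a refutation of $F=F(\cQ)$. Note that $F\subseteq F_i$ for all $i$. We form a list $\mathcal L$ that begins with the clauses of $F$ and continues with the added clauses in their order. If $C$ is added to $F_i$ by $\SR$ with witness $\sigma$, we insert further clauses immediately before $C$. Namely, for each $D\in F\cup\{C\}$ such that $C\lor\sigma(D)$ is not trivial, we insert the resolvents of a derivation of a subclause of $C\lor\sigma(D)$ from $F_i\setminus\{C\}$. By Proposition~\ref{prop:rup} and $|F|\leq4dn/3$, the list has $O(sn^2)$ entries.

Let $t=\lfloor w/(4K)\rfloor$. Since $tw/(4n)=\Omega(n)$, it suffices to show that $\mathcal L$ has at least $\exp(tw/(4n))$ entries. Suppose that it has fewer.

Call a clause \emph{long} if it has more than $w$ literals. We construct a consistent assignment $\rho$ of at most $t$ variables that satisfies all long clauses of $\mathcal L$, using the greedy method of~\cite{CEI96,BW01}. We start with the empty assignment. Assume that $|\dom(\rho)|<t$ and that some long clauses are not yet satisfied. The set $X$ that Lemma~\ref{lem:forced} provides for $\rho$ has at most $K(t+\sqrt n)\leq w/2$ elements. So each long clause has more than $w/2$ literals over $V\setminus X$. Hence some literal $l$ over $V\setminus X$ occurs in at least a $w/(4n)$ fraction of the long clauses not yet satisfied. The form $l$ has only one variable, so by Lemma~\ref{lem:forced} it is not forced by $\rho$. We can therefore extend $\rho$ consistently by making $l$ true. After $t$ such steps, at most $|\mathcal L|\exp(-tw/(4n))<1$ long clauses would remain, so the construction succeeds.

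Call an entry of $\mathcal L$ \emph{bad} if some consistent extension of $\rho$ falsifies it. The entry $\bot$ is bad, so there is a first bad entry $C$. It is not long, because $\rho$ satisfies all long clauses. By restriction, we get a consistent extension $\beta$ of $\rho$ with domain $\dom(\rho)\cup\var(C)$ that falsifies $C$. As $t+w\leq2w$, the assignment $\beta$ is small. Since $\beta$ is consistent, $C\notin F$. This leaves three cases.

\medskip\noindent{\sc Case 1:} $C$ is a resolvent of two earlier entries.
Extend $\beta$ consistently to the variable resolved upon. The result falsifies one of the two entries, which is thus bad.

\medskip\noindent{\sc Case 2:} $C$ was added with $(F_i,C)\in\HER$.
Take $G\subseteq F\subseteq F_i$ from Lemma~\ref{lem:pin}. Then $G$ is satisfiable, but its only model over $V$ extends $\beta$ and falsifies $C$. So $C$ is not redundant with respect to $G$, contrary to the definition of $\HER$.

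\medskip\noindent{\sc Case 3:} $C$ was added by $\SR$ with witness $\sigma$.
For each $D\in F\cup\{C\}$, the disjunction $C\lor\sigma(D)$ is trivial or contains an earlier entry. No earlier entry is bad, and $\beta$ falsifies $C$. Hence
\begin{equation}\label{eq:image}
\text{no consistent extension of $\beta$ falsifies $\sigma(D)$ for any $D\in F\cup\{C\}$.}
\end{equation}
We claim that $\beta$ forces $\sigma(q)$ for every $q\in\cQ$. Otherwise, some consistent extension of $\beta$ gives $\sigma(q)$ the value $1$. Restrict it to $\dom(\beta)\cup\var(\sigma(q))$, and extend the result to a consistent assignment $\beta'$ that gives a value to $\sigma(x)$ for all three $x\in\var(q)$. The assignment $x\mapsto\beta'(\sigma(x))$ violates $q$, so it falsifies one of the four clauses $D$ of $q$. Then $\beta'$ falsifies $\sigma(D)$, contradicting~\eqref{eq:image}.

By Lemma~\ref{lem:rigid}, $\beta$ thus forces $\sigma(x)+x$ for all $x\in V$. Extend $\beta$ to a consistent assignment $\beta''$ of at most $3w$ variables that gives a value to $\sigma(x)$ for all $x\in\var(C)$. Then $\beta''(\sigma(x))=\beta(x)$ for these $x$. Hence $\beta''$ falsifies $\sigma(C)$, again contradicting~\eqref{eq:image}.

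\medskip\noindent
Every case is contradictory, which proves the bound on $|\mathcal L|$.
\end{proof}

\noindent Together with Proposition~\ref{prop:her} and Theorem~\ref{thm:good}, this gives:

\begin{cor}\label{cor:local}
For all sufficiently large $n$ divisible by $3$, there is an unsatisfiable 3-CNF formula with $n$ variables, each occurring in $O(1)$ clauses, that requires $(\cP\cup\SR)^-$ refutations of length $2^{\Omega(n)}$ for every local redundancy property $\cP$.
\end{cor}

\section{Comparison with Other Proof Systems}

Every unsatisfiable formula with $n$ variables has a resolution refutation with at most $2^n$ steps, so the exponent in Theorem~\ref{thm:main} is optimal up to a constant factor. By Proposition~\ref{prop:two}, ``local'' cannot be replaced by ``$2$-local'' in Corollary~\ref{cor:local}. We next compare our systems with those that may introduce variables or delete input clauses. By $\mathsf{DBC}^-$ we denote the system that adds blocked clauses and asymmetric tautologies without new variables and may delete any clause.

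\begin{cor}\label{cor:sep}
The formulas $F(\cQ)$, for good systems $\cQ$, require refutations of length $2^{\Omega(n)}$ in each of $\SEMBC^-$, $\SPR^-$, $\PR^-$, and $\SR^-$. They have refutations of polynomial size in Frege systems, in extended resolution, and in $\mathsf{DBC}^-$.
\end{cor}

\begin{proof}
The lower bounds are special cases of Theorem~\ref{thm:main}. The Frege upper bound is the standard one. As $\cQ$ is unsatisfiable, $\Sigma I=1$ for some $I\subseteq\cQ$. Write all parities as formulas of polynomial size along one fixed balanced binary tree with leaf set $V$. By induction along this tree, there are Frege proofs of polynomial size that the parities of two sets add up to the parity of their symmetric difference. A Frege proof can therefore add the equations of $I$ one at a time. Extended resolution simulates Frege systems~\cite{CR79}. Finally, Chi~\cite[Corollary~5.5]{Chi26} shows that unsatisfiable linear systems modulo $2$ of bounded width and bounded degree have $\mathsf{DBC}^-$ refutations of polynomial size.
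\end{proof}

\noindent In particular, $\SPR^-$ does not simulate Frege systems, which answers the question of Buss and Thapen. Moreover, blocked clauses with new variables simulate extended resolution~\cite{Kul99}. Theorem~\ref{thm:main} therefore fails if we allow either new variables or the deletion of input clauses. The following table summarizes the situation for $\cP^-$ refutations:

\medskip
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|}
\hline
Property $\cP$ & Earlier exponential bound & Shortest refutation of $F(\cQ)$\\
\hline
Blocked clauses & \cite{Kul99} & $2^{\Theta(n)}$\\
$\RAT$ & \cite{BT21} & $2^{\Theta(n)}$\\
Set-blocked clauses & \cite{Yol24} & $2^{\Theta(n)}$\\
\hline
$\SEMBC=\SEM_1$ & none & $2^{\Theta(n)}$\\
$\SPR$, $\PR$, $\SR$ & none & $2^{\Theta(n)}$\\
$\HER\cup\SR$ & none & $2^{\Theta(n)}$\\
\hline
$\SEM_r$ for $r\geq2$ & impossible & $O(n)$\\
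\hline
\end{tabular}
\end{center}

\section{Conclusion}

We showed that semantic blocking is the first level of a strict hierarchy whose $r$-th level is the most general redundancy property of radius $r$. In refutations, the first level differs exponentially from all others. Radius two refutes every unsatisfiable formula in linearly many steps. Radius one needs $2^{\Omega(n)}$ steps on sparse parity formulas, even when it is enlarged to hereditary redundancy and combined with substitution redundancy. A solver whose reasoning is expressed by these properties must introduce variables or delete input clauses to refute such formulas efficiently.

Our formulas are obtained at random, and their degree is a very large constant. It would be useful to have explicit formulas of small degree. Our argument also depends on keeping the input clauses, and superpolynomial lower bounds for refutations with unrestricted deletion remain open.

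\end{document}
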